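\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Trail}}
\newcommand{\Al}{\operatorname{Alert}}
\newcommand{\cG}{\mathcal{G}}

\title{Dynamic $k$-Edge and $k$-Vertex Connectivity\\ with Polylogarithmic Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $k$, we give fully dynamic algorithms for $k$-edge connectivity and $k$-vertex connectivity with polylogarithmic worst-case update and query time. They answer queries about a pair of vertices and about the whole graph, and they are correct with high probability against an adaptive adversary. Meierhans, Probst Gutenberg, and Yeh recently obtained this bound for connectivity and $2$-edge connectivity. For $k\ge 3$, no polylogarithmic bound was known for either problem, even with amortization. For biconnectivity, even subpolynomial worst-case update time was open.

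Randomness enters only through static expander decompositions. Consequently, we also obtain deterministic algorithms with $n^{o(1)}$ worst-case update and query time.
\end{abstract}

\section{Introduction}

We study two problems on an $n$-vertex graph that undergoes edge insertions and deletions.
\begin{itemize}
\item \emph{$k$-Edge Connectivity:} A \emph{pair query} asks whether two given vertices are joined by $k$ edge-disjoint paths. A \emph{global query} asks whether the graph is $k$-edge connected.
\item \emph{$k$-Vertex Connectivity:} A pair query asks for $k$ internally vertex-disjoint paths instead, and a global query asks whether the graph is $k$-vertex connected. The cases $k=2,3$ are called biconnectivity and triconnectivity.
\end{itemize}
Meierhans, Probst Gutenberg, and Yeh \cite{MPY26} achieved polylogarithmic worst-case update time for connectivity, minimum spanning tree, and $2$-edge connectivity. We extend their connectivity results to every constant $k$ and to vertex cuts.\footnote{Throughout, $\Ot(\cdot)$ hides a polynomial in $\log n$ whose degree and coefficients may depend on $k$.}

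\begin{theorem}\label{thm:main}
For every fixed $k$, there are fully dynamic algorithms for $k$-Edge Connectivity and $k$-Vertex Connectivity that process each update, pair query, and global query in $\Ot(1)$ worst-case time, after $\Ot(n+m)$ initialization time on a graph with $m$ edges. A pair query with a negative answer also returns a minimum cut between the two vertices. Over any polynomial number of operations chosen by an adaptive adversary, all answers are correct with high probability.
\end{theorem}

\begin{theorem}\label{thm:det}
The same problems have deterministic algorithms with $n^{o(1)}$ worst-case update and query time. If Lemma~\ref{lem:decomp} (static expander decomposition) can be made deterministic with polylogarithmic overheads, then so can Theorem~\ref{thm:main}.
\end{theorem}

Theorem~\ref{thm:main} settles the biconnectivity problem posed in \cite{MPY26}. We use their minimum spanning tree algorithm as a subroutine and do not improve it. Unconditional deterministic polylogarithmic worst-case time remains open, already for $k=1$.

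\subsection{Previous Work}

\paragraph{Edge Connectivity.}
Polylogarithmic amortized bounds for $k\le 2$ are classical \cite{HLT01}. For larger constant $k$, the best bound was $n^{o(1)}$, due to Jin and Sun \cite{JS21} for pair queries and to Jin, Sun, and Thorup \cite{JST24} for global queries. These algorithms, and that of \cite{EHL26} for global cuts, also handle superconstant $k$, which we do not address. Polylogarithmic time for every constant $k$ was known when all updates are given in advance \cite{CDK21}.

\paragraph{Vertex Connectivity.}
Biconnectivity can be maintained in polylogarithmic amortized time \cite{HLT01,HNRS25}. For triconnectivity, polylogarithmic bounds are known under insertions, and the fully dynamic case is noted as open in \cite{CR26}. See \cite{AHKR26} for recent work on general vertex connectivity under insertions. We know of no earlier fully dynamic algorithm for general graphs with subpolynomial update and query time for any $k\ge3$. Oracles for vertex failures, such as \cite{DP20}, assume a fixed underlying graph.

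\paragraph{Techniques We Build On.}
The periodically rebuilt hierarchy of real subgraphs, in which recourse adds up over the layers, is from \cite{MP26,MPY26}. We use tree partitions \cite{Fre85} and fault-tolerant certificates obtained from many subgraphs \cite{DK11,KP21}. Our static treatment of small cuts follows the vertex sparsifiers of \cite{CDK21,SY22} and uses important separators \cite{Mar06,CLL09}. Appendix~\ref{app:partition} adapts the cut-matching game \cite{KRV09,KKOV07} in the form used by \cite{CGL20}. The auxiliary vertex in Section~\ref{sec:global} is a standard device from connectivity augmentation \cite{Fra92}. The new parts are the walks of Section~\ref{sec:edges} and the guesses of Section~\ref{sec:candidates}, which control the recourse in the presence of small cuts.

\section{Overview}

Let $c=k-1$. Both problems reduce to finding a minimum separator with at most $c$ vertices between two query vertices. We maintain $O(\log n)$ layers of geometrically decreasing size. The main difficulty is recourse. If every change to one layer caused two changes to the next, the update time would be polynomial. Each of our layers therefore relies only on actual edges of the graph, so that one deletion damages it only once. A layer has two tasks.

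\paragraph{Sparsifying Edges under Vertex Failures.}
Layer $j$ stores a forest and a short list of further edges. To shorten the list, we group the low-degree vertices into connected \emph{units}. A few dynamic spanning forests then certify that most edges are redundant unless a failure hits one of their units.

This does not suffice for graphs like $K_{2,n}$. There we must detach entire small components, called \emph{pockets}, whose neighbors all have high degree. When a new edge arrives at a pocket, the pocket has to be reattached. Its neighbors may lie in pockets of later layers, so reattaching all of them would cascade. For a fixed set of failures, however, one surviving neighbor suffices. The cascade becomes a single \emph{walk} up the hierarchy, and only $O(\log n)^c$ such walks are possible.

\paragraph{Sparsifying the Candidates for the Separator.}
Layer $j$ also stores a set $Z_j$ of candidate vertices. We partition the layer into clusters in which every small separator has a small side. Then only a constant number of candidates per boundary vertex need to be kept.

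An update can make nearby candidates relevant again, so we \emph{alert} them. An alerted vertex can in turn make candidates of later layers relevant, which is a second cascade. But it does so only if it actually belongs to the separator. We therefore record with each alerted vertex the set of vertices that led to it, as a \emph{guess} for a part of the separator. Guesses with more than $c$ vertices are dropped, so the cascade has depth $c$ however many layers there are.

\section{Preliminaries}

\paragraph{Separations.}
Fix $c\ge1$. We write $N_H(X)$ for the neighbors of $X$ outside $X$, and $N_H[X]=X\cup N_H(X)$. A labeling $\sigma$ of vertices by $\{0,1,*\}$ \emph{respects} a pair $uv$ if $\{\sigma(u),\sigma(v)\}\ne\{0,1\}$. It is a \emph{separation} of a graph if it respects every edge. Its \emph{stars} are the vertices labeled $*$, and its \emph{sides} are the other two classes.

A vertex set $F$ is \emph{lighter} than $F'$ if it is smaller, or if the sizes are equal and the largest identifier in $F\triangle F'$ belongs to $F'$. This is a total order. It is unaffected by adding the same disjoint set to both sets.

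\paragraph{The Separator Problem.}
The dynamic graph $G$ is initially empty and has a fixed set $V^\circ\subseteq V$ of \emph{deletable} vertices. A query $(a,b)$ asks for the lightest subset of $V^\circ\setminus\{a,b\}$ that separates $a$ from $b$, if there is one of size at most $c$.

For edge connectivity, subdivide every edge and make only the subdividing vertices deletable. For vertex connectivity, make all vertices deletable, and temporarily subdivide the edge $ab$ if it exists. By Menger's theorem this answers pair queries. The vertex set grows polynomially, which is harmless because we store a vertex only once it is used.

Time counts \emph{operations}, that is, updates and queries. Each operation \emph{names} two vertices. The graph at time $t$ is $G^{(t)}=(V,E^{(t)})$. A reinserted edge counts as a new edge.

\paragraph{Tools.}
A multigraph is a $\phi$-expander if every cut has at least $\phi$ times as many edges as the smaller of the degree sums of its two sides. Isolated vertices are allowed.

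\begin{lemma}[\cite{SW19}]\label{lem:decomp}
For some $\eta=\Ot(1)$, a randomized algorithm with running time $\Ot(m/\phi)$ partitions the vertices of an $m$-edge graph, with high probability, into parts that induce $\phi$-expanders and have at most $\eta\phi m$ edges between them.
\end{lemma}

\begin{lemma}[\cite{MPS26}, in the form of {\cite[Lemma 3.3]{MPY26}}]\label{lem:prune}
For some $\gamma=\Ot(1)$, the following holds. Given an $m$-edge $\phi$-expander undergoing at most $\phi m/\gamma$ deletions, one can deterministically maintain a growing set of pruned edges whose removal leaves a $\phi/\gamma$-expander. Each deletion takes $\gamma/\phi^2$ time and prunes at most $\gamma/\phi^2$ edges.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.1]{MPY26}}]\label{lem:msf}
A minimum spanning forest can be maintained in $\Ot(1)$ worst-case time per edge update, with high probability against an adaptive adversary. Failure is reported. The only randomized step is Lemma~\ref{lem:decomp}.
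\end{lemma}

The data structures in the last two lemmas have near-linear initialization time. We measure all error probabilities in terms of $n$, also on smaller graphs. For this we run the cut-matching game inside Lemma~\ref{lem:decomp} for $O(\log^2 n)$ rounds, and we run $O(\log n)$ copies of Lemma~\ref{lem:msf}.

\begin{lemma}[Important separators \cite{Mar06,CLL09}]\label{lem:important}
Let $z\in Y\subseteq V(H)$. Among the connected sets $R$ with $z\in R\subseteq Y$ and $|N_H(R)|\le r$, at most $4^r$ are maximal under inclusion.
\end{lemma}

Indeed, join a new vertex $z'$ to all vertices outside $Y$. For each maximal $R$, the set $N_H(R)$ is an important $z$--$z'$ separator of size at most $r$, and it determines $R$. The cited works bound the number of these by $4^r$.

\paragraph{Layers.}
Let $L=\lceil 2\log_2 n\rceil$. A \emph{chain} consists of layers $0,1,\dots,j$, where $j\le L$, with birth times $\tau_0<\dots<\tau_j$. Each layer is built from its predecessors and then processes all operations after its birth. Layer $j$ has a forest $T_j$, a set $A_j$ of further edges, and a vertex set $Z_j$. These never change, and $B_j=T_j\cup A_j$ is a subset of $E^{(\tau_j)}$. In layer $0$, we have $T_0=\emptyset$ and $A_0=E^{(\tau_0)}$, and $Z_0$ is the set of non-isolated vertices.

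\paragraph{Skeletons.}
Let $S$ be the Steiner forest in $T_j$ of the vertices in $Z_j$ and the endpoints of $A_j$. Call these vertices, and the branching vertices of $S$, \emph{exact}. The other vertices of $S$ form paths. Contract each maximal such path to a \emph{path vertex}, and add the edges of $A_j$. The result is the \emph{skeleton} $K_j$, which has size $O(|A_j|+|Z_j|)$. Each of its edges is an edge of $B_j$.

The \emph{spine} of a vertex of $K_j$ is the vertex or path that it represents. Its \emph{bag} is the spine together with the subtrees of $T_j$ that hang from it outside $S$. The bags are disjoint subtrees of $T_j$, and only edges of $K_j$ leave them in $B_j$.

We store forests in top trees \cite{AHLT05}, made persistent \cite{DSST89} by keeping their memory in a persistent search tree. Copying a forest, linking, and cutting then take $\Ot(1)$ time. As in \cite{MPY26}, we compute $K_j$ in time near-linear in its size. Cutting its edges in a copy of $T_j$ lets us find the bag of any vertex in $\Ot(1)$ time.

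\section{An Edge Sparsifier for Vertex Failures}\label{sec:edges}

This section defines $T_{j+1}$ and $A_{j+1}$. The sets $Z_j$ may be arbitrary here. We use two parameters $s\le D$, both $\Ot(1)$, which are fixed in Section~\ref{sec:sizes}.

\subsection{The Algorithm}

\paragraph{Units.}
A vertex of $K_j$ is \emph{heavy} if its degree exceeds $D$. Remove from $T_j$ all edges of $K_j$ at heavy vertices. Then add edges of $A_j$ until the remaining edges of $K_j$ in the forest span every component of $K_j$ minus the heavy vertices. Call the resulting forest $T_j^+$. The edges of $B_j\setminus T_j^+$ are \emph{suspended}.

Such a component is a \emph{pocket} if the sum of its degrees in $K_j$ is less than $s$. We split every other component into subtrees, called \emph{islands}, with degree sums in $[s,3sD]$. To do so, repeatedly cut off a deepest subtree with degree sum at least $s$, and attach the remainder to an adjacent part.

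Pockets and islands are \emph{units}. We identify a unit with the union of its bags. Thus every unit is connected in $T_j^+$, and a pocket is an entire tree of $T_j^+$. The neighbors of a pocket are heavy. For each pocket we order its neighbors and fix one \emph{exit edge} to each. A unit is \emph{damaged} once an edge with an endpoint in it is deleted after time $\tau_j$.

\paragraph{Links.}
The \emph{nodes} of layer $j$ are its heavy vertices and islands. Every suspended edge between two distinct nodes gives a \emph{link}, which \emph{uses} that edge. Every pocket gives a link between each pair of its neighbors, which uses the two exit edges. The \emph{objects} of a link are its two nodes and its pocket, if it has one. A link is \emph{alive} while its edges exist and its objects are undamaged.

Give the heavy vertices and units distinct identifiers in $[n]$. A \emph{filter} consists of one of the first $3c\lceil\log_2 n\rceil+1$ primes and at most $c$ residues modulo that prime. It \emph{blocks} the objects whose identifiers have these residues. There are $\alpha=\Ot(1)$ filters. Given at most $c$ objects and at most three others, some filter blocks all of the former and none of the latter, because one of the primes divides none of the $3c$ differences.

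For each filter, we use Lemma~\ref{lem:msf} with fixed distinct weights to maintain a spanning forest of the alive links that have no blocked object. A deletion in $G$ kills $\Ot(1)$ links. Hence it causes $\Ot(1)$ links to enter these forests.

\begin{definition}\label{def:context}
A \emph{context} $(j,t,F)$ consists of a chain up to layer $j$, a time $t\ge\tau_j$, and a set $F$ of at most $c$ vertices. A unit of a layer $i<j$ is \emph{spoiled} in this context if
\begin{enumerate}
\item it is damaged by time $t$, or
\item it meets $F$, or it meets $Z_\ell$ for some $i<\ell\le j$, or
\item it is a pocket and contains a heavy vertex of a layer $\ell$ with $i<\ell<j$.
\end{enumerate}
A suspended edge of layer $i<j$ is \emph{released} if it has an endpoint in a spoiled unit of that layer, or if it is used by a link that belonged to one of the layer's forests at some time in $[\tau_i,t]$. The \emph{sources} of the context are the pairs $(e,i)$ with $e$ a released edge of layer $i$, and the pairs $(e,0)$ with $e$ inserted during $(\tau_0,t]$.
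\end{definition}

The \emph{birth context} of layer $j$ is $(j,\tau_j,\emptyset)$. The spoiled units and the sources only grow as we pass through the birth contexts of layers $0,\dots,j$ and then to $(j,t,F)$. The \emph{batch} of a source is the first layer in whose birth context it is a source. If there is none, its batch is $j+1$ and it is \emph{pending}. The batch of $(e,i)$ always exceeds $i$.

\paragraph{Walks.}
In a context $(j,t,F)$, the \emph{walk} from $(u,i)$ is the sequence $p_i=u,p_{i+1},\dots,p_j$ defined as follows. If $p_\ell$ lies in an unspoiled pocket of layer $\ell$ that has a neighbor outside $F$, then $p_{\ell+1}$ is the first such neighbor, reached by its exit edge. Otherwise $p_{\ell+1}=p_\ell$. We write $p_\ell(u,i)$ when the start matters. The walk is constant if $u\in F$, and it avoids $F$ otherwise.

The \emph{trial walk} for layer $j$ and a set $F$ follows the same rule, except that ``unspoiled'' refers to the birth context of layer $j$. Let $\Tr_j(u,i)$ consist of the vertices and exit edges of the trial walks from $(u,i)$, over all $F$ with $|F|\le c$. This set does not change over time.

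\paragraph{The Next Layer.}
Let $T_{j+1}=T_j^+\cap E^{(\tau_{j+1})}$. For each source $(uv,i)$ of batch $j+1$ in the birth context of layer $j+1$, provided that $uv$ still exists, take $uv$ and the edges of $\Tr_{j+1}(u,i)$ and $\Tr_{j+1}(v,i)$. Let $A_{j+1}$ consist of the edges taken that are not in $T_{j+1}$. It does no harm to process an older source again.

\subsection{Analysis}

\begin{claim}\label{clm:nest}
Let $P$ be a pocket of layer $i$ that is unspoiled in $(j,t,F)$. Its tree is contained in $T_\ell\cap E^{(t)}$ for all $i<\ell\le j$. Every pocket of a layer $\ell$ with $i<\ell<j$ that meets $P$ contains $P$.
\end{claim}
\begin{proof}
A forest edge is lost only when it is deleted or is incident to a heavy vertex. Either event would spoil $P$. So $P$ is also connected in $T_\ell^+$ for $\ell<j$, and pockets of layer $\ell$ are entire trees of this forest.
\end{proof}

\begin{claim}\label{clm:trail}
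Every trail has size at most $\rho=(2L+1)(L+1)^c$ and can be computed in $\Ot(1)$ time. For $i\le\beta\le j$, the part $p_i,\dots,p_\beta$ of the walk from $(u,i)$ in any context $(j,t,F)$ uses only vertices and exit edges of $\Tr_\beta(u,i)$.
\end{claim}
\begin{proof}
Suppose that $F'\subseteq F$ and that the trial walk for $F'$ never moves to a vertex of $F$. Then it is also the trial walk for $F$. So we find all trial walks by starting from $F'=\emptyset$ and branching, to depth $c$, on which of the at most $L$ vertices moved to is added to $F'$. This gives the first statement.

For the second, compare the walk with the trial walk for layer $\beta$ and $F$. They agree until they reach a pocket $P$ that is unspoiled in the birth context of layer $\beta$ but spoiled in $(j,t,F)$. Some vertex $y\in P$ is responsible. It is an endpoint of an edge deleted after $\tau_\beta$, or lies in $F$, or lies in $Z_\ell$ with $\ell>\beta$, or is heavy in a layer $\ell\ge\beta$. By Claim~\ref{clm:nest}, every later pocket below layer $\beta$ that contains the current vertex of the walk also contains $y$. Such a pocket is spoiled in $(j,t,F)$ for the same reason. Hence the walk does not move again before $p_\beta$.
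\end{proof}

The next lemma shows that $B_j$ and the pending sources capture connectivity under any $c$ vertex failures.

\begin{lemma}[Extension]\label{lem:extend}
Fix a context $(j,t,F)$ and a labeling $\sigma$ of $V$ with stars $F$. Suppose that $\sigma$ respects every edge of $B_j\cap E^{(t)}$, and that it respects the pair $p_j(u,i)\,p_j(v,i)$ for every pending source $(uv,i)$ with $uv\in E^{(t)}$. Then $G^{(t)}$ has a separation $\sigma_0$ with stars $F$ such that $\sigma_0(u)=\sigma(p_j(u,0))$ for all $u$.
\end{lemma}
\begin{proof}
Consider only sources whose edges exist at time $t$. For $\ell=j,\dots,0$, we construct a labeling $\sigma_\ell$ with stars $F$ such that
\begin{enumerate}
\item[(a)] $\sigma_\ell$ respects $B_\ell\cap E^{(t)}$;
\item[(b)] $\sigma_\ell$ respects $p_\ell(u,i)\,p_\ell(v,i)$ for each source $(uv,i)$ with $i\le\ell$ and batch greater than $\ell$;
\item[(c)] $\sigma_\ell(p_\ell(u,i))=\sigma(p_j(u,i))$ for all $u$ and all $i\le \ell$.
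\end{enumerate}
We start with $\sigma_j=\sigma$. For $\ell=0$, properties (a) and (b) cover all edges of $G^{(t)}$, so the lemma follows.

Suppose that $\sigma_{\ell+1}$ is given. We first note that it also respects $p_{\ell+1}(u,i)\,p_{\ell+1}(v,i)$ for sources $(uv,i)$ of batch exactly $\ell+1$. Indeed, $uv\in B_{\ell+1}$. Each move of the two walks up to that point crosses an unspoiled pocket and an exit edge. By Claims~\ref{clm:nest} and~\ref{clm:trail}, it is realized by a path in $B_{\ell+1}\cap E^{(t)}$ that avoids $F$. So $\sigma_{\ell+1}$ is constant along both walks.

Obtain $\sigma_\ell$ from $\sigma_{\ell+1}$ by relabeling each unspoiled pocket of layer $\ell$ that has a neighbor outside $F$. The whole pocket receives the label of its first such neighbor. Then $\sigma_\ell(p_\ell)=\sigma_{\ell+1}(p_{\ell+1})$ for every walk, which gives (b) and (c).

It remains to prove (a). The edges of $T_\ell^+\cap E^{(t)}$ belong to $B_{\ell+1}$, and we relabeled only entire trees of $T_\ell^+$. So these edges are respected. In particular, $\sigma_\ell$ is constant on every undamaged unit of layer $\ell$ that avoids $F$. The released edges of layer $\ell$ are respected by (b) with $i=\ell$.

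Next, take an alive link whose objects avoid $F$. At most $c$ objects meet $F$, so some filter blocks these and none of the objects of the link. The forest of that filter contains a path between the two nodes of the link. All objects on this path are undamaged and avoid $F$, and all edges used by it are released. Hence the two nodes have the same label.

Finally, let $e\in E^{(t)}$ be a suspended edge that is not released and has no endpoint in $F$. Each endpoint is heavy or lies in an unspoiled unit. If both lie in the same unit, then $e$ is respected. If $e$ joins two nodes, apply the previous paragraph to its link. Otherwise $e$ joins a pocket to a heavy vertex $z$. The pocket has the label of its first neighbor $z'\notin F$. Either $z'=z$, or the previous paragraph applies to the pocket's link between $z'$ and $z$.
\end{proof}

\section{A Candidate Sparsifier for Small Separators}\label{sec:candidates}

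This section defines $Z_{j+1}$. We need two lemmas, proved in the appendices. Given a partition of the edges of a graph into \emph{clusters}, we view each cluster $X$ as a subgraph. We write $\partial X$ for the set of its vertices that also belong to another cluster.

\begin{lemma}[Robust partition]\label{lem:partition}
Let $1/\eps$ and $1/\delta$ be $\Ot(1)$. In $\Ot(m)$ time, one can partition the edges of an $m$-edge graph into clusters with $\sum_X|\partial X|\le\eps m$. Under edge deletions, one can then maintain a growing set of \emph{discarded} edges, containing all deleted edges, such that with high probability:
\begin{enumerate}
\item At most $\delta m$ edges are discarded initially. Each deletion takes $\Ot(1)$ time and discards $\Ot(1)$ edges.
\item For every cluster $X$ and every labeling with at most $c$ stars that respects the undeleted edges of $X$, one of the two sides is incident to at most $q$ undiscarded edges of $X$.
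\end{enumerate}
Here $q=\Ot(1)$ depends on $\eps$ but not on $\delta$.
\end{lemma}

Let $H$ be a graph with a set $\Gamma$ of \emph{terminals} and a set of \emph{allowed} vertices. A separation $\sigma$ with at most $c$ stars is \emph{optimal} if its non-terminal stars are allowed, and no separation agreeing with $\sigma$ on $\Gamma$ has a lighter set of non-terminal stars, all of them allowed.

\begin{lemma}[Cover]\label{lem:cover}
In $|V(H)|^{O(c)}$ time, one can compute a set of $2^{O(c)}|\Gamma|$ vertices, called the \emph{cover}, that contains the stars of every optimal separation.
\end{lemma}

\subsection{The Algorithm}

Apply Lemma~\ref{lem:partition} to $K_j$. An edge of $K_j$ is \emph{dead} if it has been deleted from $G$, or if it is incident to a path vertex whose spine has lost an edge. Each deletion in $G$ kills at most two edges, which we pass to Lemma~\ref{lem:partition} as deletions. The symbols $K_j$ and $X$ continue to denote the original graphs.

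\paragraph{Pieces and Cells.}
A \emph{piece} of a graph is a connected vertex set that has at most $q$ incident edges and at most $c$ neighbors. A vertex lies in at most $(q+2)^c$ pieces, and these can be listed in $\Ot(1)$ time. To see this, run a search from the vertex. It discovers at most $q+1$ vertices, and we branch on which of them are the neighbors of the piece.

For a cluster $X$ and $z\in\partial X$, let $Y_z$ be the union of the pieces of $X$ that contain $z$. The \emph{regions} of $z$ are the maximal connected sets $R$ with $z\in R\subseteq Y_z$ and $|N_X(R)|\le c$. There are at most $4^c$ of them by Lemma~\ref{lem:important}. We find them by brute force, since $|N_X[Y_z]|=\Ot(1)$. Let $R_1,R_2,\dots$ be all regions in $X$, and put
\[
\Sigma_X=\partial X\cup\bigcup_r N_X(R_r),\qquad I_r=R_r\setminus(\Sigma_X\cup R_1\cup\dots\cup R_{r-1}).
\]
The sets $I_r$ are the \emph{cells}. A neighbor of $I_r$ cannot lie in an earlier region $R_{r'}$, as $I_r$ avoids $N_X[R_{r'}]$. So it lies in $N_X(R_r)$, or it is a vertex of $\Sigma_X$ whose first region is $R_r$. Therefore
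\begin{equation}\label{eq:cells}
|\Sigma_X|+\sum_r|N_X(I_r)|\le 2^{O(c)}|\partial X|.
\end{equation}
For each cell $I$, compute the cover of the graph formed by the edges incident to $I$, with terminals $N_X(I)$ and allowed vertices $Z_j\cap V^\circ$.

\paragraph{Alerts.}
A vertex $u\in V$ \emph{touches} the vertex of $K_j$ whose bag contains $u$, if there is one. If that is a path vertex, then $u$ also touches its two neighbors. There are two kinds of alerts.
\begin{enumerate}
\item[(A1)] Touching $x$ alerts $x$ and all vertices in the cell of $x$, if it has one. If $x$ belongs to exactly one cluster $X$, it also alerts $N_X[Q]$ for every piece $Q\ni x$ of $X$.
\item[(A2)] Suppose that edges of $X$ are discarded, initially or during an operation. Let $X'$ consist of the edges of $X$ that are undiscarded afterwards. For every endpoint $x$ of a newly discarded edge, we alert $x$ and $N_{X'}[Q]$ for every piece $Q\ni x$ of $X'$.
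\end{enumerate}
A vertex of $Z_j$ is \emph{kept} if it lies in some $\Sigma_X$ or some cover, or is alerted by the initial discards.

For a time $t>\tau_j$, let $U_j(t)$ consist of the vertices of the following trails:
\begin{itemize}
\item $\Tr_j(u,0)$ for both vertices $u$ named by operation $t$;
\item $\Tr_j(u,i)$ for both endpoints $u$ of each source $(e,i)$ of $(j,t,\emptyset)$ that is not a source of $(j,t-1,\emptyset)$.
\end{itemize}
For a vertex $y\in V$, let $U_j[y]$ consist of $y$ and the vertices of $\Tr_j(u,i)$, where $i<j$ and $u$ is an endpoint of a suspended edge incident to the unit of layer $i$ that contains $y$.

Let $\Al_j(t)$ be the set of vertices of $Z_j$ alerted by the touches of $U_j(t)$ or by the discards at time $t$. Let $\Al_j[y]$ be the set of vertices of $Z_j$ alerted by the touches of $U_j[y]$. The latter does not depend on time. Both sets have size at most some $\mu=\Ot(1)$ and can be computed in $\Ot(1)$ time.

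\paragraph{Guesses.}
Let $\cG_{-1}(t)$ consist of the two singletons named by operation $t$. For $t>\tau_j$, layer $j$ computes the family $\cG_j(t)$ of \emph{guesses}, which consists of
\begin{itemize}
\item all sets in $\cG_{j-1}(t)$;
\item the sets $\{v\}$ with $v\in\Al_j(t)$;
\item the sets $\Phi\cup\{v\}$ of size at most $c$ with $\Phi\in\cG_{j-1}(t)$, $y\in\Phi$, and $v\in\Al_j[y]$.
\end{itemize}
Finally, $Z_{j+1}$ consists of the kept vertices of layer $j$ and all vertices of guesses in $\cG_j(t)$ for $t\in(\tau_j,\tau_{j+1}]$.

\subsection{Analysis}

\begin{claim}\label{clm:guesses}
We have $|\cG_j(t)|=\Ot(1)$.
\end{claim}
\begin{proof}
Let $g_j(d)$ count the guesses of size $d$. Then $g_{-1}(1)\le2$, $g_j(1)\le g_{j-1}(1)+\mu$, and $g_j(d+1)\le g_{j-1}(d+1)+c\mu\, g_{j-1}(d)$. By induction, $g_j(d)\le(c\mu(j+3))^d$. Only $d\le c$ occurs.
\end{proof}

For the rest of this section, let operation $t$ be a query $(a,b)$ whose answer is a set $F$ with $|F|\le c$. Let $\sigma$ be a separation of $G^{(t)}$ with stars $F$, $\sigma(a)=0$, and $\sigma(b)=1$. For a layer $j$ with $\tau_j<t$, put
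\[
U=\bigcup_{\tau_j<t'\le t}U_j(t')\ \cup\bigcup_{y\in F\setminus Z_j}U_j[y].
\]

\begin{claim}\label{clm:replace}
Let $\sigma'$ be a labeling of $V$ that respects $B_j\cap E^{(t)}$ and agrees with $\sigma$ on $U$. Suppose that its set $F'$ of stars satisfies $|F'|\le c$ and $F'\setminus Z_j=F\setminus Z_j$. Then $F'$ separates $a$ from $b$ in $G^{(t)}$.
\end{claim}
\begin{proof}
We work in the context $(j,t,F')$. Consider the walk from $(a,0)$, from $(b,0)$, or from $(u,i)$ for an endpoint $u$ of a pending source $(e,i)$. A pending source arises from an operation after $\tau_j$ or from a unit that meets $F'\setminus Z_j$. So by Claim~\ref{clm:trail}, all vertices of the walk lie in $U$.

If the walk moves, its vertices avoid $F'$, and hence they avoid $F$. The pockets that it crosses are unspoiled. They avoid $Z_j$ and $F\setminus Z_j$, and hence they avoid $F$ too. So the walk is realized by a path in $G^{(t)}-F$. Whether or not the walk moves, the $\sigma'$-label of its last vertex thus equals the $\sigma$-label of its first vertex. Since $\sigma$ respects every edge of $G^{(t)}$, Lemma~\ref{lem:extend} applies to $\sigma'$. It gives a separation with stars $F'$ that labels $a$ by $0$ and $b$ by $1$.
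\end{proof}

\begin{lemma}\label{lem:alert}
Every $v\in F\cap Z_j$ is kept, or lies in $\Al_j(t')$ for some $t'\in(\tau_j,t]$, or lies in $\Al_j[y]$ for some $y\in F\setminus Z_j$.
\end{lemma}
\begin{proof}
Call a vertex of $K_j$ \emph{touched} if a vertex of $U$ touches it. Both ends of a dead edge are touched. Define a labeling $\bar\sigma$ of $K_j$ as follows. A vertex gets $*$ if its spine meets $F$. Otherwise it gets the label of an arbitrary vertex of its spine. Then $\bar\sigma$ has at most $c$ stars and respects all edges that are not dead. Its untouched stars are exact vertices in $F\cap Z_j$, because $F\setminus Z_j\subseteq U$. We first show:
\begin{quote}
($\dagger$) No labeling of $K_j$ respects all edges that are not dead, agrees with $\bar\sigma$ on the touched vertices, and has as its untouched stars a lighter subset of $Z_j\cap V^\circ$.
\end{quote}
Given such a labeling, modify $\sigma$ at each vertex $w$ of $K_j$ whose label has changed. If the new label is $0$ or $1$, give it to the whole bag of $w$. If it is $*$, relabel only the exact vertex $w$. Edges within bags remain respected. A changed vertex is untouched, so it has no dead edge. It is also not adjacent to a path vertex whose spine meets $F$. Hence its spine and the spines of its neighbors are labeled uniformly, as prescribed by the new labeling of $K_j$, and the edges between them are respected. Nothing changes on $U$, which contains $a$ and $b$. By Claim~\ref{clm:replace}, we obtain a separator lighter than $F$, a contradiction. This proves ($\dagger$).

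Now suppose that $v\in F\cap Z_j$ satisfies none of the three alternatives. Then $v$ is untouched. By ($\dagger$), it is not isolated in $K_j$. As it is not kept, it belongs to exactly one cluster $X$, and $v\notin\Sigma_X$.

\emph{Case 1: $v$ lies in a region.} Then it lies in a cell $I$. By (A1), no vertex of $I$ is touched. By ($\dagger$), the restriction of $\bar\sigma$ to the edges incident to $I$ is an optimal separation. So $v$ lies in the cover and is kept, a contradiction.

\emph{Case 2: $v$ lies in no region.} Then $v\notin N_X[R]$ for every region $R$. Let $X'$ consist of the undiscarded edges of $X$ at time $t$. By (A2), it contains all edges at $v$. By Lemma~\ref{lem:partition}, one side of $\bar\sigma$, say side $0$, is incident to at most $q$ edges of $X'$. Let $Q$ be a component of this side in $X'$ that is adjacent to $v$. Then $Q$ is a piece of $X'$.

No edge of $X$ incident to $Q$ is discarded. Otherwise, at the last time such an edge was discarded, $Q$ already had its present edges and neighbors, and (A2) alerted $v$. So $Q$ is a piece of $X$. It contains no vertex of $\partial X$, since it would then lie in a region. It contains no touched vertex, by (A1). We may therefore relabel $v$ and all these components $Q$ by $1$. This removes a star and contradicts ($\dagger$).
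\end{proof}

\begin{lemma}\label{lem:survive}
In a chain with $\tau_L=t$, we have $F\cup\{a,b\}\subseteq Z_L$.
\end{lemma}
\begin{proof}
The singletons $\{a\}$ and $\{b\}$ are in $\cG_{L-1}(t)$, so $a,b\in Z_L$. We prove the following by induction on $j$: every $v\in F\setminus Z_j$ lies in a guess $\Phi\subseteq F$ with $\Phi\in\cG_{j-1}(t')$ for some $t'\in(\tau_j,t]$. For $j=L$ the interval is empty, which proves the lemma.

For $j=0$, a vertex of $F$ is not isolated at time $t$. If it was isolated at time $\tau_0$, a later insertion named it.

Assume the statement for some $j<L$, and let $v\in F$. We show that $v$ is kept, or lies in a guess $\Phi\subseteq F$ of $\cG_j(t')$ for some $t'\in(\tau_j,t]$. If $v\notin Z_j$, this follows from the hypothesis. Otherwise apply Lemma~\ref{lem:alert}. If $v\in\Al_j(t')$, take the guess $\{v\}$. If $v\in\Al_j[y]$ with $y\in F\setminus Z_j$, take the guess $\Phi\ni y$ given by the hypothesis. Then $\Phi\cup\{v\}$ is a subset of $F$, so it has size at most $c$ and belongs to $\cG_j(t')$.

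If $v$ is kept or $t'\le\tau_{j+1}$, then $v\in Z_{j+1}$. Otherwise $t'\in(\tau_{j+1},t]$, as required.
\end{proof}

\section{Fully Dynamic Algorithms via the Sparsifiers}

\subsection{Pair Queries}\label{sec:sizes}

\paragraph{The Schedule.}
Let $x_j=2^{L-j}$. A new copy of layer $j$ is born at each multiple $\tau$ of $x_j$ and is retained until time $\tau+4x_j$. Copies born at times up to $0$ are empty. For $j\ge1$, its predecessor is the latest copy of layer $j-1$ born no later than $\tau-x_{j-1}$. Thus in every chain,
\[
\tau_j-\tau_{j-1}\in\{2x_j,3x_j\}.
\]
A copy is retired by time $\tau_{j-1}+7x_j<\tau_{j-1}+4x_{j-1}$, so its predecessors outlive it. At any time, $O(L)$ copies exist.

\paragraph{Sizes.}
For a sufficiently large constant $C$, set
\[
s=C\alpha\rho,\qquad D=CLs\rho,\qquad \lambda=CLsD\rho.
\]
Next choose $\eps=1/(C\lambda)$, which determines $q$, and then $\delta=\eps/(q+2)^{c+1}$. Finally, let $M_j=\Pi x_j$ for a sufficiently large $\Pi=\Ot(1)$. The bounds on the number of sources and guesses per operation do not depend on $\Pi$.

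\begin{claim}\label{clm:size}
For all $j$ we have $|A_j|,|Z_j|\le M_j$. For $j\ge1$ we have $|Z_j|\le M_j/\lambda$.
\end{claim}
\begin{proof}
The claim holds for $j=0$ since $x_0\ge n^2$. Assume it for $j$, so that $K_j$ has size $O(M_j)$. The constants hidden in this proof do not depend on $C$.

By \eqref{eq:cells} and Lemma~\ref{lem:cover}, the sets $\Sigma_X$ and the covers contain $O(\eps M_j)$ vertices. The initial discards alert $O(\delta M_j(q+2)^{c+1})=O(\eps M_j)$ vertices. So at most $M_j/(4\lambda)$ vertices are kept. By Claim~\ref{clm:guesses}, the guesses contribute $\Ot(x_j)\le M_j/(4\lambda)$ vertices. Hence $|Z_{j+1}|\le M_{j+1}/\lambda$.

The sources of batch $j+1$ are of four kinds.
\begin{enumerate}
\item Layer $j$ has $O(M_j/s)$ nodes, so its initial forests release $O(\alpha M_j/s)$ edges.
\item Its $O(M_j/D)$ heavy vertices spoil pockets with $O(LsM_j/D)$ suspended edges in total.
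\item The set $Z_{j+1}$ spoils units with $O(LsD\,M_j/\lambda)$ suspended edges in total.
\item Each of the $O(x_j)$ operations in $(\tau_j,\tau_{j+1}]$ creates $\Ot(1)$ sources.
\end{enumerate}
Each source contributes at most $2\rho+1$ edges to $A_{j+1}$. By the choice of parameters, each kind contributes at most $M_j/8$ edges. So $|A_{j+1}|\le M_{j+1}$.
\end{proof}

\paragraph{Runtime Analysis.}
Every copy stores time stamps with its damaged units, released edges, and guesses. It also stores which units of its predecessors first become spoiled in its birth context. We keep the edge set of $G$ in a persistent search tree. A copy can therefore read the state at its birth time while later operations arrive.

By Claim~\ref{clm:size}, building a copy of layer $j$ takes $\Ot(M_j)=\Ot(x_j)$ time. Each later operation costs the copy $\Ot(1)$ time, given the records of its predecessors. We spread the construction, and the processing of the first $x_j$ operations, evenly over those $x_j$ steps. From then on the copy is up to date, and only then is it chosen as a predecessor. Layer $L$ has size $\Ot(1)$ and is built at once. In each step we serve the copies in increasing order of $j$. Thus each operation takes $\Ot(1)$ worst-case time.

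\paragraph{Answering a Query.}
For a query $(a,b)$ at time $t$, take the copy of layer $L$ born at time $t$. Try all sets $F\subseteq(Z_L\cap V^\circ)\setminus\{a,b\}$ with $|F|\le c$. Return the lightest one that separates $a$ from $b$ in $K_L$, or equivalently in $B_L$. This takes $\Ot(1)$ time.

If the correct answer exists, it is among these sets by Lemma~\ref{lem:survive}, and it separates $a$ from $b$ in $B_L\subseteq E^{(t)}$. Conversely, suppose that a tested set $F$ separates them in $B_L$. Since $F\cup\{a,b\}\subseteq Z_L$, the context $(L,t,F)$ has no pending sources, and the walks from $(a,0)$ and $(b,0)$ are constant. By Lemma~\ref{lem:extend}, $F$ separates $a$ from $b$ in $G^{(t)}$.

\subsection{Global Queries}\label{sec:global}

We reduce global queries to pair queries. Here $G$ is the original graph. Call a nonempty connected vertex set \emph{deficient} if it has at most $c$ neighbors (for vertex connectivity) or at most $c$ outgoing edges (for edge connectivity). In both cases it has at most $c$ neighbors. Let $h^*$ be the minimum size of a set that meets all deficient sets. An update affects only the deficient sets that contain one of its endpoints, so it changes $h^*$ by at most $2$.

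We maintain a set of \emph{hooks} that meets all deficient sets. Initially the graph is empty and every vertex is a hook. After an update, both endpoints become hooks. To \emph{test} a hook $u$, we check whether it is the only hook in some deficient set, and we drop it if not. This is a pair query $(u,\omega)$ in a second instance, where an undeletable vertex $\omega$ is joined by undeletable edges to all hooks other than $u$.

Let $f=1+(c+1)4^{c+1}$. We work in rounds. A round tests all hooks present at its start, at a rate of $100f$ tests per update.

\begin{claim}\label{clm:hooks}
At all times there are at most $7f(h^*+7)$ hooks.
\end{claim}
\begin{proof}
A round that starts with $h$ hooks lasts $r\le h/(100f)+1$ updates. Let $S$ be the set of hooks that survive their test, and let $G_0$ consist of the edges present throughout the round. When $u\in S$ was tested, some deficient set contained $u$ and no other vertex of $S$. Let $Q_u$ be the component of $u$ in the subgraph of $G_0$ induced by that set. Then $|N_{G_0}(Q_u)|\le c$.

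Either $Q_u$ contains an endpoint of one of the $r$ updates, or it is deficient at the end of the round. So some set of $h^*+2r$ vertices meets every $Q_u$, where $h^*$ is taken at the end of the round.

Each vertex $x$ lies in at most $f$ of the sets $Q_u$. This is clear if $x\in S$. Otherwise, the component of $x$ in $G_0[Q_u]-u$ avoids $S$ and has at most $c+1$ neighbors, among them $u$. So $u$ is a neighbor of a maximal connected set that contains $x$, avoids $S$, and has at most $c+1$ neighbors. Lemma~\ref{lem:important} gives the bound. The round therefore ends with at most
\[
f(h^*+2r)+2r\le fh^*+4f+h/25
\]
hooks.

We claim that $h\le2f(h^*+5)$ at the start of every round. This holds initially. If it holds at the start of a round, then throughout that round $h\le 2f(h^*+2r+5)\le 2f(h^*+7)+h/25$, and so $h\le3f(h^*+7)$. Substituting this in the displayed bound proves the inequality for the next round. During a round there are at most $h+2r\le 2h+2\le7f(h^*+7)$ hooks.
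\end{proof}

If no cut of size at most $c$ separates two vertices, every deficient set omits at most $c$ vertices, so $h^*\le c+1$. Hence we answer ``no'' whenever there are more than $7f(c+8)$ hooks. Otherwise we query all pairs of hooks. This suffices because every component left by a cut of size at most $c$ is deficient and so contains a hook. For vertex connectivity we also check that $n>k$.

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c=\max\{1,k-1\}$ for pair queries and $c=k-1$ for the hooks. Insert the initial edges one at a time. The two preceding subsections give the queries and the time bounds.

Randomness is used only in Lemmas~\ref{lem:decomp} and~\ref{lem:msf}. The former is applied to graphs that are fixed before the call, and the latter tolerates an adaptive adversary. If all calls succeed, our proofs apply to every sequence of operations. A union bound completes the proof. We abort any step that exceeds its time bound.
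\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Apart from these two lemmas, the algorithm is deterministic. All its parameters, and its time per operation, are bounded by a polynomial in $\log n$ and the overheads of the two lemmas. The degree of this polynomial depends only on $c$. Chuzhoy et al.\ \cite{CGL20} give deterministic versions of both lemmas with $n^{o(1)}$ in place of $\Ot(1)$, which proves the first statement. The second follows because Lemma~\ref{lem:msf} is itself randomized only through Lemma~\ref{lem:decomp}.
\end{proof}

\appendix

\section{Proof of the Robust Partition Lemma}\label{app:partition}

We prove Lemma~\ref{lem:partition}. Let $\kappa=\lceil 2\log_2(2m)/\eps\rceil$, and let $\delta'=1/\Ot(1)$ be fixed below. Starting from the whole edge set, we process an edge set $X$ of size $\nu$ as follows. If $\nu<4$, it becomes a cluster in which only deleted edges are discarded. Otherwise we either split $X$, or build an expander $W$ whose vertices are the edges of $X$. Put $z=\delta'\nu$.

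\paragraph{Matching or Splitting.}
Let $A,B\subseteq X$ be disjoint with $|A|\le|B|$. Form a network with a node for each edge $e\in X$ and two nodes $v^-,v^+$ for each vertex $v$ of $X$. It has arcs $v^-v^+$, and arcs $ev^-$ and $v^+e$ whenever $v$ is an endpoint of $e$, all of capacity $\kappa$. Add unit arcs from a source to $A$ and from $B$ to a sink. The total capacity is $O(\kappa\nu)$. Run $h=\Theta(\kappa/\delta')$ phases of blocking flow, in $\Ot(\nu)$ time.

If the flow has value greater than $|A|-z$, decompose it into paths. They match all but fewer than $z$ elements of $A$ into $B$, and each vertex lies on at most $\kappa$ of them. Complete the matching of $A$ into $B$ with \emph{fake} edges, which have no paths.

Otherwise, the residual distance from the source to the sink exceeds $h$. So one of the first $h$ distance layers gives a cut of residual capacity at most $z/2$, and thus of capacity at most $|A|-z/2$. Let $X_1$ be the edges on its source side, let $X_2=X\setminus X_1$, and let $S$ be the set of vertices incident to both. Each vertex of $S$ accounts for its own cut arc of capacity $\kappa$. Hence
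\[
|A\setminus X_1|+|B\cap X_1|+\kappa|S|\le|A|-z/2,
\]
which gives $|X_1|,|X_2|\ge\kappa|S|+z/2$. We recurse on $X_1$ and $X_2$.

The recursion has depth $O(\log m/\delta')$. A split increases $\sum_X|\partial X|$ by at most $2|S|\le2\min\{|X_1|,|X_2|\}/\kappa$. Charging the smaller part bounds the total by $2m\log_2(m)/\kappa\le\eps m$.

\paragraph{Building the Expander.}
Start with no edges in $W$, and proceed in rounds. We show below that there are at most $r=O(\log n)$ rounds. In each round, apply Lemma~\ref{lem:decomp} to $W$ with $\phi=1/(100\eta r)$, so that at most $\nu/100$ edges cross between parts. Make each vertex that is isolated within its part a part of its own.

If all parts have size at most $3\nu/4$, group them into $A$ and $B$ with $\nu/4\le|A|\le|B|$. Add a matching of $A$ into $B$ as above, unless $X$ is split. If some part $B$ is larger, replace $W$ by $W[B]$ together with a matching of $X\setminus B$ into $B$, again unless $X$ is split, and stop. This attaches at most one leaf to each vertex of a $\phi$-expander without isolated vertices. So the final graph $W$ is a $\phi'$-expander without isolated vertices, where $\phi'=\phi/3$.

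To bound the number of rounds, we use the entropy argument of \cite{KKOV07}. Start a particle at each vertex of $W$. In each round, a particle at a matched vertex crosses its new edge with probability $1/2$. The sum of the entropies of the $\nu$ distributions is at most $\nu\log_2\nu$. The process is doubly stochastic, so each edge carries total mass $1/2$ in each direction.

Thus, before $A$ is matched into $B$, the particles that started in $A$ have mass at most $\nu/200$ in $B$. Averaging two probabilities $x$ and $y$ never decreases entropy, and it gains at least $0.08x$ bits if $y\le x/2$. So it always gains at least $0.08(x-2y)$ bits. Summing over these particles and the new edges gives a gain of at least $0.08(\nu/4-3\nu/200)\ge\nu/100$. Hence $r=O(\log n)$ rounds suffice.

\paragraph{Processing Deletions.}
Run Lemma~\ref{lem:prune} on $W$, and first delete the fake edges. When $e\in X$ is deleted, delete the $O(\kappa r)$ edges of $W$ whose paths contain $e$, including those incident to $e$. Discard $e\in X$ as soon as an edge of $W$ incident to it is deleted or pruned.

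For each deletion in $W$, also discard $\lceil2\gamma/\phi'\rceil$ arbitrary further edges of $X$. As $W$ has at least $\nu/2$ edges, all of $X$ is discarded by the time the deletion limit of Lemma~\ref{lem:prune} is exceeded, and we then stop. Each deletion in $W$ discards at most some $\gamma'=\Ot(1)$ edges, independently of $\delta'$. There are at most $r\delta'\nu$ fake edges. So $\delta'=\delta/(r\gamma')$ gives the first property.

For the second, put an edge of $X$ in class $0$ if it has an endpoint labeled $0$, and in class $1$ otherwise. If an edge of the pruned graph $W$ joins the two classes, its path has consecutive undeleted edges of different classes. The vertex between them is a star. So at most $c\kappa r$ edges cross, and one class has degree sum at most $c\kappa r\gamma/\phi'$. Every undiscarded edge of $X$ has positive degree in the pruned graph, and it lies in class $i$ if it is incident to side $i$. We can therefore take $q=\max\{4,\lceil c\kappa r\gamma/\phi'\rceil\}$. \qed

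\section{Proof of the Cover Lemma}\label{app:cover}

We prove Lemma~\ref{lem:cover}. Suppose first that $H$ has a separation with at most $c$ stars and more than $3c$ terminals on each side. We can find one by trying all sets of stars and solving a subset-sum problem on the components. Replace $H$ by the two subgraphs induced by one side together with the stars, and make the stars terminals in both. An optimal separation of $H$ restricts to an optimal separation of each subgraph, since an improvement could be pasted back into $H$.

Repeat this while possible. A split turns $\beta$ terminals into $\beta_1,\beta_2>3c$ terminals with $(\beta_1-2c)+(\beta_2-2c)\le\beta-2c$. Since $\beta_i\le3(\beta_i-2c)$, the final graphs have at most $3|\Gamma|$ terminals in total.

It remains to treat a graph in which every separation with at most $c$ stars has a side with at most $3c$ terminals. For each terminal $z$, list the maximal connected sets $R$ that contain $z$, contain no other terminal, and have at most $4c$ neighbors. By Lemma~\ref{lem:important}, there are at most $4^{4c}$ of them. Put $z$ and $N(R)$ in the cover. For each of the at most $3^{4c+1}$ labelings of $N(R)\cup\{z\}$, also add the lightest set of allowed stars in $R\setminus\{z\}$ with which the labeling extends to $R$, if one of size at most $c$ exists. This adds $2^{O(c)}$ vertices per terminal, and brute force takes $|V(H)|^{O(c)}$ time.

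Let $\sigma$ be optimal, with at most $3c$ terminals on side $0$, and let $v$ be a non-terminal star. Then $v$ is adjacent to a component $Q$ of side $0$ that contains a terminal. Otherwise we could relabel $v$ and all adjacent components of side $0$ by $1$, and so remove a star.

Let $z$ be a terminal of $Q$ that is closest within $Q$ to a neighbor of $v$. The component of $z$ in $Q$ minus the other terminals is adjacent to $v$ and has at most $4c$ neighbors. So it is contained in one of the listed sets $R$, and $v\in N[R]$. If $v\in N(R)$, it is in the cover. If $v\in R$, then by optimality the stars of $\sigma$ in $R\setminus\{z\}$ form the set that we added for the labels of $\sigma$ on $N(R)\cup\{z\}$. \qed

\end{document}
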